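# Square-root remainders in the hyperbolic circle problem for typical surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** The hyperbolic circle problem asks for the number of geodesic arcs of length at most $R$ joining two points of a closed hyperbolic surface. Selberg bounded the remainder by $O(e^{2R/3})$, and the expected bound is $O(e^{(1/2+\epsilon)R})$. We show that, for each $\epsilon>0$, the expected bound holds for almost every sufficiently tangle-free surface, simultaneously for all pairs of points. In particular, it holds for a Weil–Petersson random surface with probability tending to one as the genus grows. The proof resembles the mechanism by which Anantharaman and Monk obtain square-root remainders for averaged counting functions. Pieces of geodesic that occur alone cancel under integration over Teichmüller space, and the remaining pieces come in pairs.

**Contents.** 1. Introduction. 2. Coordinates on Teichmüller space and variation of distances. 3. Expression of the gradient as a sum over junctions. 4. The norm of the junction matrices. 5. Proof of the exponential sum bound. 6. Proof of the crucial counting estimate. 7. Proof of the results on the circle problem. Appendix: List of notations.

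## 1. Introduction

### 1.1. Main results and motivations

Throughout, $\mathbb D$ is the Poincaré disc, with origin $o$ and distance $d$, and $X=\Gamma\backslash\mathbb D$ is a closed oriented hyperbolic surface of genus $g\ge2$. "Almost every" refers to the Weil–Petersson measure on the moduli space $\mathcal M_g$. The associated probability measure is $\mathbb P_g$.

#### 1.1.1. The counting function and its principal term

For $z,w\in\mathbb D$, let
$$\mathcal N_X(R;z,w)=\#\{\gamma\in\Gamma: d(z,\gamma w)\le R\}.$$
Let $(\phi_j)_{j\ge0}$ be a real orthonormal basis of Laplace eigenfunctions on $X$, with eigenvalues $0=\lambda_0<\lambda_1\le\cdots$. Let $\Phi_j$ be the radial eigenfunction on $\mathbb D$ with eigenvalue $\lambda_j$ and $\Phi_j(0)=1$.

**Definition 1.1.** The *principal term* of $\mathcal N_X$ is
$$P_X(R;z,w)=\sum_{\lambda_j<1/4}\phi_j(z)\phi_j(w)\cdot2\pi\int_0^R\Phi_j(r)\sinh r\,dr .$$
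The *remainder exponent* $\alpha(X)$ is the infimum of the numbers $\alpha$ such that $\sup_{z,w}|\mathcal N_X-P_X|=O(e^{\alpha R})$ as $R\to\infty$.

If $\lambda_j=s_j(1-s_j)$ with $s_j>1/2$, the radial factor above equals $\sqrt\pi\,\frac{\Gamma(s_j-1/2)}{\Gamma(s_j+1)}e^{s_jR}+O(e^{R/2})$. So $P_X$ is the usual main term [Iw, Ch. 12].

#### 1.1.2. Known bounds

The study of $\mathcal N_X$ goes back to Delsarte and Huber [Hu]. Selberg proved that $\alpha(X)\le2/3$; see [Gü] and [Iw, Theorem 12.1]. Phillips and Rudnick [PR] proved that $\alpha(X)\ge1/2$, and it is conjectured that $\alpha(X)=1/2$.

Better bounds are known after averaging. The exponent $1/2$ is valid in mean square over the radius [Ch]. Smooth averages over the centre $z=w$ satisfy the bound with exponent $7/12$ for the modular group [PeR], and $5/8$ for any lattice [Bi1]. Biró obtained $9/14$ in local mean square for the modular group [Bi2]. For prescribed centres, a logarithmic gain is known at pairs of Heegner points [CCLR].

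To our knowledge, the inequality $\alpha(X)<2/3$ was not known for any closed surface.

#### 1.1.3. Statement of the main results

Our hypothesis is a form of the tangle-free condition of Monk and Thomas [MT].

**Definition 1.2.** Let $\kappa,\rho>0$. For $\zeta\in\mathbb D$, let $\Gamma(\zeta)$ be the group generated by the $\gamma\in\Gamma$ with $d(\zeta,\gamma\zeta)\le\rho$. We call $X$ *$(\kappa,\rho)$-tangle-free* if its systole is at least $\kappa$ and every $\Gamma(\zeta)$ is trivial or cyclic.

**Theorem 1.3.** *For all $\kappa,\epsilon>0$ there exists $\rho$ such that, in every genus, almost every $(\kappa,\rho)$-tangle-free surface satisfies*
$$\tfrac12\le\alpha(X)\le\tfrac12+\epsilon .$$

The hypothesis holds, for instance, whenever the systole is large enough in terms of $\epsilon$. It also holds for typical surfaces of large genus, where the principal term simplifies.

**Theorem 1.4.** *Let $\epsilon>0$. With $\mathbb P_g$-probability tending to one as $g\to\infty$, there is a constant $C(X)$ such that, for all $z,w\in\mathbb D$ and $R\ge0$,*
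$$\Big|\mathcal N_X(R;z,w)-\frac{e^R}{4(g-1)}\Big|\le C(X)\,e^{(1/2+\epsilon)R}.$$

**Remark 1.5.** The exceptional set of surfaces does not depend on $z$, $w$ or $R$, and $z=w$ is allowed. The theorems show that Selberg's exponent can be lowered, and they prove the conjecture in the limit of large genus. They do not give $\alpha(X)=1/2$ for an individual surface, and they say nothing about arithmetic surfaces. We do not estimate $\rho$ or $C(X)$.

### 1.2. Full statement in terms of exponential sums

**Notation 1.6.** For $p\ne q$ in $\mathbb D$, we measure distance by
$$\ell(p,q)=\log\big(2\cosh d(p,q)-2\big)=\log\frac{4|p-q|^2}{(1-|p|^2)(1-|q|^2)} .$$
Fix a smooth $\chi\ge0$, supported in $[-1,1]$, with $\sum_{n\in\mathbb Z}\chi(x-n)=1$. For integers $n,t$, put
$$S_X(n,t;z,w)=\sum_{\gamma\in\Gamma}\chi\big(\ell(z,\gamma w)-n\big)\,e^{it\ell(z,\gamma w)} ,$$
omitting any term with $\gamma w=z$.

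This sum has $O(e^n)$ terms. Spectral theory handles small $t$. Our main technical result handles large $t$.

**Theorem 1.7.** *For $\kappa>0$ and an integer $m\ge6$, there exists $\rho$ with the following property. For almost every $(\kappa,\rho)$-tangle-free $X$ and all large enough $n$,*
$$\sup_{z,w}|S_X(n,t;z,w)|\le e^{(\frac12+\frac{11}m)n}\qquad\text{for all integers } e^{3n/m}\le t\le e^n .$$

### 1.3. Outline of the proof

#### 1.3.1. Single and doubled pieces

Anantharaman and Monk [AM] show that the coefficients in the large-genus expansion of averaged geodesic counts consist of a principal term and a remainder of square-root size. In their coordinates on Teichmüller space, the length of a curve is nearly a sum of contributions from its pieces. A piece that stands alone carries a coordinate in which one can integrate by parts. A piece that is traversed twice, or shielded by another, produces only half the growth and is bounded directly.

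A similar dichotomy appears here, with the genus fixed and the length tending to infinity. We integrate $|S_X|^{2m}$ over a small ball in Teichmüller space. Only the $2m$-tuples of arcs whose length gradients almost cancel survive, and we must show that they are hardly more numerous than the diagonal tuples. The only theorem of [AM] that we use is the spectral gap, in §7.2.

#### 1.3.2. Junction matrices

We cut each arc into $m$ pieces. Its gradient is then a sum of terms depending on one piece and terms depending on two consecutive pieces. The number of surviving tuples is therefore controlled by the norm of a matrix describing a single junction. The trace method bounds this norm in terms of the number of approximate linear relations among the gradients of a bounded number of points at infinity.

#### 1.3.3. The counting estimate

The gradient of a point $x$ at infinity is the Poincaré series of a quadratic differential with a simple pole at $x$. On a tangle-free surface, a pole can only be cancelled by another pole. At each scale, this leaves at most half of the points free, which is the source of the exponent $1/2$.

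#### 1.3.4. Other sources

Passing from a moment to a count of near-coincidences is the method of Vinogradov's mean value theorem and of the double large sieve [BI]. Averaging over a finite-dimensional family of metrics appears in [PT], and error terms for generic flows are studied in [Ts]. Proposition 3.1 is a differentiated form of the avalanche principle [GS]. The reduction to a junction operator is modelled on the use of the fractal uncertainty principle in [DZa, DZw]. Section 4 combines the broad–narrow induction of [BG] with non-backtracking walks [Bo] and an inclusion–exclusion in the spirit of [Pi].

#### 1.3.5. Plan of the paper

Section 2 computes the gradients, and §3 decomposes them. Section 4 bounds the junction matrices, assuming the counting estimate (Proposition 4.3). Theorem 1.7 is proved in §5, and the counting estimate in §6. Theorems 1.3 and 1.4 are deduced in §7.

**Notation 1.8.** Outside §6, the constants $c$, $C$ and those implicit in $O(\cdot)$ and $\asymp$ may depend on $X$ and on fixed integer parameters, unless they are called absolute. They never depend on $n,t,z,w$. The number $\rho$ never depends on $X$ or on its genus.

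## 2. Coordinates on Teichmüller space and variation of distances

We fix $X$ and work in a chart centred at $X$. The facts on quasiconformal maps used here are in [AB] and [Ah, Ch. III, V, VI].

### 2.1. The chart

Let $Q$ be the real vector space of holomorphic quadratic differentials on $X$, with norm $\|\varphi\|=\int_X|\varphi|$. Let $\mathcal B$ be the space of harmonic Beltrami differentials. The pairing $\langle\mu,\varphi\rangle=\operatorname{Re}\int_X\mu\varphi$ identifies $Q$ with the dual of $\mathcal B$.

For small $\mu\in\mathcal B$, let $F_\mu$ be the quasiconformal map of the sphere that has coefficient $\mu$ on $\mathbb D$, commutes with the reflection $p\mapsto p^*=1/\bar p$, and fixes $1,i,-1$. The surfaces $X_\mu=F_\mu\Gamma F_\mu^{-1}\backslash\mathbb D$ form a smooth chart of Teichmüller space. We write $\nabla$ for the differential at $\mu=0$, which takes values in $Q$, and set
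$$\ell_\mu(p,q)=\ell(F_\mu p,F_\mu q).$$

**Lemma 2.1.** *On a fixed neighbourhood of $0$ in $\mathcal B$, the derivatives of order $j$ of $\mu\mapsto\ell_\mu(p,q)$ are bounded by $C_j(1+|\ell(p,q)|)$, for all $p\neq q$.*

*Proof.* The cross-ratio $\frac{(p-q)(p^*-q^*)}{(p-p^*)(q-q^*)}$ equals $-e^{\ell(p,q)}/4$. Extend a real basis of $\mathcal B$ to the sphere by reflection, and allow complex linear combinations. The cross-ratio $f$ of the images of $p,q,p^*,q^*$ is then holomorphic on a fixed complex ball, by [AB], and omits $0,1,\infty$. Schottky's theorem, applied to $f$ and $1/f$, gives $|\log|f||\le C(1+|\ell(p,q)|)$ on a smaller ball. Interior estimates for the harmonic function $\log|f|$ conclude. ∎

### 2.2. Gradients of pairs of points

The vector field $\dot F=\frac{d}{ds}F_{s\mu}|_{s=0}$ is symmetric under reflection and solves $\bar\partial\dot F=\mu$ on $\mathbb D$. In any disc model it is therefore given by
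$$\dot F(x)=T(x)-x^2\,\overline{T(1/\bar x)}+Y(x),\qquad T(x)=\frac1\pi\iint_{\mathbb D}\frac{\mu(y)}{x-y}\,dA(y), \tag{2.1}$$
where $dA$ is Euclidean area and $Y$ is a Killing field depending linearly on $\mu$. In particular, $\dot F$ has modulus of continuity $O(h\log(1/h))$ on $\overline{\mathbb D}$.

**Notation 2.2.** We set
$$D(p,q)=\nabla\ell_\mu(p,q),\qquad K(p,q)=\nabla\log|F_\mu p-F_\mu q|^2,\qquad W(x)=\nabla\arg F_\mu(x).$$
Here $D$ is defined for distinct points of $\mathbb D$, $K$ for distinct points of $\overline{\mathbb D}$, and $W$ on $\partial\mathbb D$.

The function $D$ is $\Gamma$-invariant. With $B(p)=\nabla\log(1-|F_\mu p|^2)$, we have
$$D(p,q)=K(p,q)-B(p)-B(q). \tag{2.2}$$
At a fixed positive distance from the diagonal, $K$ has modulus of continuity $O(h\log(1/h))$. On the circle,
$$K(x,y)=\big(W(x)-W(y)\big)\cot\tfrac{\arg x-\arg y}{2}. \tag{2.3}$$

### 2.3. Gradients of points at infinity

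Let $\theta_\zeta$ be the visual angle on $\partial\mathbb D$ seen from $\zeta\in\mathbb D$. For $x\in\partial\mathbb D$, define, in any disc model centred at $\zeta$,
$$\psi_{\zeta,x}=\frac{2}{\pi i}\,\frac{\bar x}{x-y}\,dy^2 .$$
This rational quadratic differential does not depend on the model. It is integrable on $\mathbb D$. It has a triple pole at $\zeta^*$ and a simple pole at $x$, whose residue (a covector at $x$) is $-\frac2\pi d\theta_\zeta$. Its Poincaré series is
$$\Psi_{\zeta,x}=\sum_{\gamma\in\Gamma}\psi_{\gamma\zeta,\gamma x}\in Q .$$

**Lemma 2.3.** *For each $\zeta\in\mathbb D$ there is a subspace $V_\zeta\subset Q$ of dimension at most $3$ such that, for all $x\in\partial\mathbb D$,*
$$\frac{d\theta_\zeta}{d\theta_o}(x)\,W(x)\in\Psi_{\zeta,x}+V_\zeta .$$

*Proof.* The left-hand side, paired with $\mu$, is the angular velocity of $x$ in a model centred at $\zeta$. In that model, the first two terms of (2.1) contribute
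$$2\operatorname{Im}(\bar xT(x))=\operatorname{Re}\iint_{\mathbb D}\mu\,\psi_{\zeta,x}=\langle\mu,\Psi_{\zeta,x}\rangle .$$
The Killing field contributes $y_0+y_1\cos\theta_\zeta(x)+y_2\sin\theta_\zeta(x)$, where the $y_i$ are linear forms in $\mu$ that do not depend on $x$. Let $V_\zeta$ be their span. ∎

## 3. Expression of the gradient as a sum over junctions

Fix $m\ge6$ and a compact set $\mathcal K\subset\mathbb D$ containing a fundamental domain. For $z,w\in\mathcal K$ and $n$ large, let
$$\mathcal G=\{\gamma\in\Gamma:|\ell(z,\gamma w)-n|\le2\}.$$
Let $N$ be the power of $2$ in $[e^{n/m},2e^{n/m})$. We call the $N$-th roots of unity *grid points*.

The pieces will belong to
$$\mathcal A=\{a\in\Gamma:|d(o,ao)-n/m|\le C_1\},$$
where $C_1$ is large in terms of $X$ and $\mathcal K$. For $a\in\mathcal A$, let $a^+$ and $a^-$ be grid points nearest to $ao$ and $a^{-1}o$. The elements with a given $a^+$ send $o$ into a hyperbolic ball of bounded radius, and similarly for $a^-$. Hence the maps $a\mapsto a^\pm$ have fibres of bounded size, and $\#\mathcal A=O(N)$.

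**Proposition 3.1.** *There are functions $f_1,\dots,f_m:\mathcal A\to Q$, depending on $n,z,w$, with the following property. Every $\gamma\in\mathcal G$ can be written $\gamma=a_1\cdots a_m$, with $a_j\in\mathcal A$ and $|a_j^--a_{j+1}^+|\ge c$, in such a way that*
$$D(z,\gamma w)=\sum_{j=1}^mf_j(a_j)+\sum_{j=1}^{m-1}K(a_j^-,a_{j+1}^+)+O\Big(\frac{\log N}N\Big). \tag{3.1}$$

*Proof.* For $1\le j<m$, choose $\delta_j\in\Gamma$ such that $p_j=\delta_jo$ is within bounded distance of the point at distance $jn/m$ from $z$ on $[z,\gamma w]$. Put $\delta_0=1$, $\delta_m=\gamma$, $p_0=z$, $p_m=\gamma w$ and $a_j=\delta_{j-1}^{-1}\delta_j$.

Fix $1\le j<m$ and translate by $\delta_j^{-1}$, so that $p_j=o$. The geodesic now passes at bounded distance from $o$, from $a_j^{-1}o$ and from $a_{j+1}o$. Consequently, in the Euclidean metric, $p_0$ is within $O(1/N)$ of $a_j^-$, and $p_{j+1}$ is within $O(1/N)$ of $a_{j+1}^+$. Moreover $|a_j^--a_{j+1}^+|\ge c$. By (2.2) and the continuity of $K$,
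$$\begin{aligned}&D(p_0,p_{j+1})-D(p_0,p_j)-D(p_j,p_{j+1})\\&\qquad=K(a_j^-,a_{j+1}^+)-K(a_j^-,o)-K(o,a_{j+1}^+)+2B(o)+O\Big(\frac{\log N}N\Big).\end{aligned}$$
The left-hand side is $\Gamma$-invariant, so we may sum over $j$. For fixed $z,w$, the term $D(p_{j-1},p_j)$ depends only on $j$ and $a_j$. Collecting the terms that involve a single piece gives (3.1). ∎

## 4. The norm of the junction matrices

### 4.1. Definition and statement

A *dyadic arc* is obtained by cutting the circle into $2^j$ equal half-open arcs, with $j\ge3$. Its length $|I|$ is less than $1$. Two dyadic arcs are *separated* if they have the same length and are neither equal nor adjacent.

Fix a probability density on $\mathcal B$ whose Fourier transform $\omega$ is smooth, nonnegative and supported in the unit ball of $Q$. Let $\xi$ be a random vector with this density, dilated by $\lambda=N/\log^2N$. Thus
$$\mathbb E\,e^{i\langle\xi,\varphi\rangle}=\omega(\lambda\varphi)\in[0,1]. \tag{4.1}$$
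This vanishes if $\|\varphi\|>1/\lambda$, and is at least $1/2$ if $\|\varphi\|\le c/\lambda$.

For disjoint arcs $I,J$, the *junction matrix* $M_{I,J}$ has entries $e^{i\langle\xi,K(x,y)\rangle}$, where $x\in I$ and $y\in J$ are grid points.

**Proposition 4.1.** *For $\kappa>0$ and an integer $k\ge2$, there exists $\rho$ with the following property. If $X$ is $(\kappa,\rho)$-tangle-free and $I_0,J_0$ are fixed separated arcs, then for large $N$,*
$$\mathbb E\,\|M_{I_0,J_0}\|^{2k}\le CN^{k+6}.$$

### 4.2. Removing backtracking

**Lemma 4.2.** *Let $H$ be a Hermitian matrix, and let $(\Pi_i)$ be orthogonal projections with sum the identity. Put $H_{ij}=\Pi_iH\Pi_j$ and $\beta=\max_i\|\Pi_iH\|$. Let*
$$H^{[k]}=\sum H_{i_0i_1}H_{i_1i_2}\cdots H_{i_{k-1}i_k},$$
*the sum being over sequences with $i_{j-1}\ne i_{j+1}$ for $0<j<k$. Then*
$$\|H\|\le2^k\max\big(\beta,\|H^{[k]}\|^{1/k}\big).$$

*Proof.* For $r\ge2$, let $G_r=\sum_{i,j}H_{ij}H_{ji}H_{ij}\cdots$, with $r$ factors. We have $\|H_{ij}\|\le\beta$ and $\sum_{i,j}\|H_{ij}f\|^2\le\beta^2\|f\|^2$. Applying Cauchy–Schwarz to the two outer factors gives $\|G_r\|\le\beta^r$.

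Expand $\prod_j(1-\mathbf 1_{i_{j-1}=i_{j+1}})$ as a sum over subsets of $\{1,\dots,k-1\}$. The empty set gives $H^k$. Any other subset gives a product in which each maximal run of $r-1$ consecutive elements contributes a factor $G_r$, and each remaining step contributes a factor $H$. Since $\beta\le\|H\|$,
$$\|H^k-H^{[k]}\|\le2^{k-1}\beta^2\|H\|^{k-2}.$$
So either $\|H\|\le2^{k/2}\beta$, or $\|H\|^k\le2\|H^{[k]}\|$. ∎

### 4.3. The counting estimate

The following statement is the only place where tangle-freeness is used. It is proved in §6.

**Proposition 4.3.** *Given an integer $q\ge1$ and reals $A\ge1$, $\kappa>0$, there exist $\rho$ and $C$ with the following property. Let $X$ be $(\kappa,\rho)$-tangle-free. Let $I_1,\dots,I_q$ be dyadic arcs, $V_0\subset Q$ a subspace of dimension at most $2$, and $\tau\le1$ a power of $2$. Call $(x_i)\in\prod I_i$ a solution if there are reals $c_i$ such that*
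$$A^{-1}\le|c_i|\,|I_i|\le A\qquad\text{and}\qquad\operatorname{dist}\Big(\sum_{i=1}^qc_iW(x_i),\,V_0\Big)\le\tau .$$
*Then the solutions lie in at most $C\tau^{-q/2-1}$ boxes $\prod I_i'$, where $I_i'\subset I_i$ is dyadic and $|I_i'|=\tau|I_i|$.*

The total number of such boxes is $\tau^{-q}$.

### 4.4. Proof of Proposition 4.1

Set $\eta=2^{-2k(k+2)}$. Call a pair of dyadic arcs $I\subset I_0$, $J\subset J_0$ *large* if $\lambda|I||J|\ge1/\eta$.

Given a large pair, cut $I$ and $J$ into blocks of lengths $\eta|I|$ and $\eta|J|$. Each block contains grid points. Keeping only the even or only the odd blocks on each side, we write $M_{I,J}$ as a sum of four submatrices. For each of them, say $M'$, let
$$H=\begin{pmatrix}0&M'\\M'^*&0\end{pmatrix},$$
and let the $\Pi_i$ be the projections onto the blocks.

#### 4.4.1. Non-backtracking walks

We claim that
$$\mathbb E\,\|H^{[k]}\|^2\le CN^{k+3}. \tag{4.2}$$

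We bound the operator norm by the Hilbert–Schmidt norm. The square of the latter is a sum of terms $e^{\pm i\langle\xi,\varphi\rangle}$, where
$$\varphi=\sum_{j\in\mathbb Z/2k}(-1)^jK(z_j,z_{j+1}).$$
The grid points $z_j$ lie alternately in $I$ and $J$. For $j\ne0,k$, the points $z_{j-1}$ and $z_{j+1}$ lie in distinct blocks of the same parity. By (4.1), it suffices to count the sequences with $\|\varphi\|\le1/\lambda$.

By (2.3), $\varphi=\sum_jb_jW(z_j)$, where the $b_j$ are real and
$$|b_j|=\frac{2\,|z_{j+1}-z_{j-1}|}{|z_j-z_{j+1}|\,|z_j-z_{j-1}|}.$$
Let $\Delta\le2$ be the Euclidean distance between $I_0$ and $J_0$. The two factors in the denominator are comparable to $\Delta$, with absolute constants. If $j\neq0,k$ and $z_j\in I$, the numerator is between $\eta|J|$ and $|J|$, up to absolute constants. The same holds with $I$ and $J$ exchanged.

Hence, for $j\neq0,k$, the numbers $c_j=b_j\Delta^2/(|I||J|)$ satisfy the condition of Proposition 4.3, with $A$ an absolute multiple of $1/\eta$. In particular, $A$ depends only on $k$. Let $\tau$ be the power of $2$ with $4\le\tau\lambda|I||J|<8$.

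Fix $z_0$ and $z_k$, in $O(N^2)$ ways, and let $V_0$ be the span of $W(z_0)$ and $W(z_k)$. Proposition 4.3, with $q=2k-2$, confines the other points to $C\tau^{-k}$ boxes. Both $\tau|I|N$ and $\tau|J|N$ are at least $1$, so each box contains at most $(\tau|I|N)^k(\tau|J|N)^k$ tuples of grid points. The total is at most
$$CN^2\big(\tau|I||J|N^2\big)^k\le CN^2\big(N\log^2N\big)^k,$$
which proves (4.2).

#### 4.4.2. Induction on scales

Let $Z$ be the maximum of $\|H^{[k]}\|^{1/k}$ over all large pairs and all choices of parity. There are $O(N^2)$ of these, so $\mathbb E Z^{2k}\le CN^{k+5}$.

For a large pair, Lemma 4.2 gives
$$\|M_{I,J}\|\le2^{k+2}\max\Big(Z,\ \max_{I'}\|M_{I',J}\|,\ \max_{J'}\|M_{I,J'}\|\Big),$$
where $I'$ and $J'$ run over the blocks. We iterate this inequality, starting from $(I_0,J_0)$. Each step multiplies $|I||J|$ by $\eta$, so after at most $\log N/\log(1/\eta)$ steps the pair is no longer large. At that point the Hilbert–Schmidt bound gives
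$$\|M_{I,J}\|\le(N^2|I||J|)^{1/2}\le CN^{1/2}\log N.$$
By the choice of $\eta$, the accumulated factor is at most $N^{1/(2k)}$. Therefore
$$\|M_{I_0,J_0}\|^{2k}\le CN\big(Z^{2k}+N^k\log^{2k}N\big),$$
and taking expectations proves the proposition. ∎

## 5. Proof of the exponential sum bound

We now prove Theorem 1.7. Take $\rho$ from Proposition 4.1 with $k=m(m-1)$. In §§5.1–5.3, $X$ is a fixed $(\kappa,\rho)$-tangle-free surface.

### 5.1. Tuples with cancelling gradients

**Proposition 5.1.** *For large $n$ and all $z,w\in\mathcal K$, the number of $(\gamma_1,\dots,\gamma_{2m})\in\mathcal G^{2m}$ such that*
$$\Big\|\sum_{i=1}^{2m}(-1)^iD(z,\gamma_iw)\Big\|\le e^{-n/m} \tag{5.1}$$
*is at most $Ce^{(m+2)n}$.*

*Proof.* Fix a generation of dyadic arcs so fine that points at distance at least $c$ lie in separated arcs, with $c$ as in Proposition 3.1. Call $\mathbf a\in\mathcal A^m$ a *chain* if, for each $j<m$, the points $a_j^-$ and $a_{j+1}^+$ lie in separated arcs of this generation. Let $\widetilde D(\mathbf a)$ be the right-hand side of (3.1) without its error term.

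Proposition 3.1 maps $\mathcal G$ injectively into the set of chains. A tuple satisfying (5.1) gives a tuple of chains with
$$\Big\|\sum_i(-1)^i\widetilde D(\mathbf a_i)\Big\|=O\Big(\frac{\log N}{N}\Big)=o(1/\lambda).$$
By (4.1), the number of these is at most $2\,\mathbb E|\Sigma|^{2m}$, where $\Sigma=\sum_{\mathbf a}e^{i\langle\xi,\widetilde D(\mathbf a)\rangle}$ is a sum over all chains.

We can write
$$\Sigma=\mathbf 1^{\mathsf T}U_1\widetilde MU_2\widetilde M\cdots\widetilde MU_m\mathbf 1 .$$
Here $U_j$ is the diagonal unitary matrix with entries $e^{i\langle\xi,f_j(a)\rangle}$. The $(a,a')$ entry of $\widetilde M$ is $e^{i\langle\xi,K(a^-,a'^+)\rangle}$ if $a^-$ and $a'^+$ lie in separated arcs, and $0$ otherwise.

The maps $a\mapsto a^\pm$ have bounded fibres, so $\|\widetilde M\|\le C\max\|M_{I_0,J_0}\|$, the maximum being over a fixed finite set of separated pairs. Since $|\Sigma|\le\#\mathcal A\cdot\|\widetilde M\|^{m-1}$, Proposition 4.1 yields
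$$\mathbb E|\Sigma|^{2m}\le CN^{2m}N^{m(m-1)+6}\le CN^{m(m+2)},$$
where we used $m\ge6$. This is the claim, because $N^m\asymp e^n$. ∎

### 5.2. Integration by parts

Let $e^{3n/m}\le t\le e^n$ and $\sigma=t^{-1/2}/n$. For $z,w\in\mathcal K$, write
$$S(\mu)=S_{X_\mu}(n,t;F_\mu z,F_\mu w)=\sum_{\gamma\in\Gamma}\chi\big(\ell_\mu(z,\gamma w)-n\big)e^{it\ell_\mu(z,\gamma w)} .$$
Fix a smooth, compactly supported $b\ge0$ on $\mathcal B$, equal to $1$ on the unit ball.

**Lemma 5.2.** *For large $n$, we have $\displaystyle\int_{\mathcal B}|S(\sigma\mu)|^{2m}\,b(\mu)\,d\mu\le Ce^{(m+2)n}$.*

*Proof.* By Lemma 2.1, only elements of $\mathcal G$ contribute. Expand the $2m$-th power. Since $t\sigma^2n\le1$, Lemma 2.1 also shows that each term has the form
$$\int h(\mu)\,e^{it\sigma\langle\mu,\varphi\rangle}\,d\mu,\qquad\varphi=\sum_i(-1)^iD(z,\gamma_iw),$$
where $h$ has fixed compact support and uniformly bounded derivatives of each order. The term is therefore $O_j\big((1+t\sigma\|\varphi\|)^{-j}\big)$ for every $j$.

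If (5.1) fails, then $t\sigma\|\varphi\|\ge e^{n/(2m)}/n$. There are $O(e^{2mn})$ terms in all, so for $j$ large these contribute $O(1)$. The other terms are bounded, and Proposition 5.1 counts them. ∎

### 5.3. Uniformity in the two points

Let $\mathcal Z_{n,t}$ be the set of surfaces $X'$ in Teichmüller space such that
$$\sup_{z,w}|S_{X'}(n,t;z,w)|>e^{(1/2+11/m)n}.$$
Fix Fenchel–Nielsen coordinates. In them, the Weil–Petersson measure is Lebesgue measure.

**Lemma 5.3.** *There is $n_0(X)$ such that, for $n\ge n_0(X)$ and $e^{3n/m}\le t\le e^n$, the set $\mathcal Z_{n,t}$ fills at most a proportion $e^{-3n}$ of the Euclidean ball with centre $X$ and radius $t^{-1/2}n^{-2}$.*

*Proof.* The set $F_\mu(\mathcal K)$ contains a fundamental domain for $X_\mu$. For small $\mu$, the maps $F_\mu$ are uniformly $\frac12$-Hölder on $\mathcal K$. Take an $e^{-4n}$-net of $\mathcal K$, which gives $O(e^{16n})$ pairs $(z,w)$. Moving $z$ and $w$ to nearby net points changes $S(\mu)$ by $O(e^n\cdot t\cdot e^{-2n})=O(1)$.

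For each pair, Lemma 5.2 and Markov's inequality show that $|S(\mu)|>\frac12e^{(1/2+11/m)n}$ on a proportion $O(e^{-20n})$ of the ball $\{\|\mu\|\le\sigma\}$. So $\mathcal Z_{n,t}$ fills a proportion $O(e^{-4n})$ of that ball.

For large $n$, the image of this ball contains the Euclidean ball of the statement. The ratio of their volumes is $O(n^{6g-6})$, and the lemma follows. ∎

### 5.4. End of the proof

Fix a bounded region of the coordinate space and an integer $n_1$. Let $\mathcal T$ be the set of $(\kappa,\rho)$-tangle-free $X$ in this region with $n_0(X)\le n_1$.

For $n\ge n_1$ and $t$ in the above range, put $r=t^{-1/2}n^{-2}$ and choose a maximal $r$-separated subset of $\mathcal T$. The balls of radius $r$ around its points cover $\mathcal T$ and have bounded overlap. By Lemma 5.3, $\mathcal T\cap\mathcal Z_{n,t}$ has outer measure $O(e^{-3n})$.

These bounds are summable over $n$ and $t\le e^n$. By the Borel–Cantelli lemma, almost every point of $\mathcal T$ lies in only finitely many $\mathcal Z_{n,t}$. Countably many sets $\mathcal T$ cover the tangle-free surfaces, so Theorem 1.7 follows. ∎

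## 6. Proof of the crucial counting estimate

We first show that poles cancel only against other poles. We then apply this fact one scale at a time.

### 6.1. Cancellation of poles

**Lemma 6.1.** *Given an integer $h\ge1$ and reals $A'\ge1$, $\kappa,\epsilon>0$, there exist $\rho,\tau_0>0$ with the following property. Suppose that $X$ is $(\kappa,\rho)$-tangle-free, and that the reals $c_j$ satisfy $|c_j|\le A'$, $|c_1|\ge1/A'$ and*
$$\Big\|\sum_{j=1}^hc_j\Psi_{\zeta_j,x_j}\Big\|\le\tau_0 .$$
*Then, with distances on the circle measured by $\theta_{\zeta_1}$, one of the following holds.*

*(a) The group $\Gamma(\zeta_1)$ is nontrivial, and $x_1$ is within $\epsilon$ of one of its two fixed points.*

*(b) There are $j\ne1$ and $\gamma\in\Gamma$ such that $d(\zeta_1,\gamma\zeta_j)\le\rho/2$, the point $\gamma x_j$ is within $\epsilon$ of $x_1$, and*
$$\frac{d\theta_{\gamma\zeta_j}}{d\theta_{\zeta_1}}(\gamma x_j)\ge\frac1{2hA'^2}.$$

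*Proof.* Suppose there is a sequence of counterexamples with $\rho\to\infty$ and $\tau_0\to0$. Conjugate so that $\zeta_1=o$. Translate each other pair $(\zeta_j,x_j)$ by an element of $\Gamma$ so that $\zeta_j$ is as close as possible to $o$.

After passing to a subsequence, the $c_j$ and $x_j$ converge, and each $\zeta_j$ either converges or leaves every compact set. We may also assume that the groups converge in the Chabauty topology, to a group $\Gamma_\infty$. By the systole bound, $\Gamma_\infty$ is discrete and its nontrivial elements are hyperbolic. By tangle-freeness it is abelian. So it is trivial or infinite cyclic.

Let $O$ be the hyperbolic ball of radius $1$ around $o$. Its $\Gamma$-translates overlap at most $C(\kappa)$ times. Hence
$$\sum_{\gamma:\ d(o,\gamma\zeta)>r}\int_O|\psi_{\gamma\zeta,\gamma x}|\le C(\kappa)\int_{\{d(\zeta,\cdot)>r-1\}}|\psi_{\zeta,x}| ,$$
and the right-hand side tends to $0$ as $r\to\infty$, uniformly in $\zeta$ and $x$. Likewise, $\int_O|\varphi|\le C(\kappa)\|\varphi\|$ for $\varphi\in Q$. We may therefore pass to the limit, and obtain
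$$\sum_{j}c_j\sum_{\gamma\in\Gamma_\infty}\psi_{\gamma\zeta_j,\gamma x_j}=0\quad\text{on }O, \tag{6.1}$$
where $j$ runs over the indices for which $\zeta_j$ converges.

If $\Gamma_\infty$ is nontrivial, each $\psi_{\zeta_j,x_j}$ has at most simple poles at its two fixed points. The series then converges geometrically, to a meromorphic differential, on the sphere with these two points removed. In either case, (6.1) extends by analytic continuation to the complement of the fixed points, if any.

If the limit point $x_1$ is a fixed point, then (a) holds far enough along the sequence.

Otherwise the residue of (6.1) at $x_1$ vanishes. The stabiliser of $x_1$ is trivial, so each index $j$ contributes at most one term to this residue. The index $1$ contributes $-\frac2\pi c_1\,d\theta_o$. Thus there are $j\ne1$ and $\gamma\in\Gamma_\infty$ with $\gamma x_j=x_1$ and
$$|c_j|\,\frac{d\theta_{\gamma\zeta_j}}{d\theta_o}(x_1)\ge\frac{|c_1|}h.$$
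Then (b) holds far enough along the sequence. Both cases contradict our assumption. ∎

### 6.2. Passing from one scale to the next

We use the notation of Proposition 4.3. Let $L$ be a large integer, to be chosen in §6.3. In this subsection, constants depend on $q,A,\kappa$, but **not** on $L$ or $X$.

Consider a box $\prod I_i'$ of dyadic arcs $I_i'\subset I_i$ with $|I_i'|=r|I_i|$. Let $\zeta_i$ be $1-|I_i'|$ times the midpoint of $I_i'$. On $I_i'$ we have $d\theta_{\zeta_i}/d\theta_o\asymp1/|I_i'|$, with absolute constants. Cut $I_i'$ into $2^L$ equal *children*. Each has $\theta_{\zeta_i}$-length comparable to $2^{-L}$.

Let $V=V_0+\sum_iV_{\zeta_i}$, which has dimension at most $d_0=3q+2$. By Lemma 2.3, every solution in the box satisfies
$$\operatorname{dist}\Big(\sum_ic_i'\Psi_{\zeta_i,x_i},\,V\Big)\le\frac\tau r \tag{6.2}$$
for some reals $c_i'$ with $1/A'\le|c_i'|\le A'$. Here $A'$ is an absolute multiple of $A$.

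Take $\rho$ and $\tau_0$ from Lemma 6.1, with $h=q(d_0+1)$ and $\epsilon=2^{-L}$. We may assume $\tau_0\le2^{-L}$. Put $c_*=1/(2hA'^2)$. For the rest of this subsection, suppose that
$$(d_0+1)\,\tau/r\le\tau_0. \tag{6.3}$$

**Definition 6.2.** A child of $I_i'$ is *axial* if $\Gamma(\zeta_i)$ is nontrivial and the child is within $\theta_{\zeta_i}$-distance $2\epsilon$ of one of its fixed points.

A child $u'$ of $I_j'$ *drives* a non-axial child $u$ of $I_i'$ if there are $\gamma\in\Gamma$ and $x\in\gamma u'$ such that:

- $d(\zeta_i,\gamma\zeta_j)\le\rho/2$;
- $x$ is within $\theta_{\zeta_i}$-distance $\epsilon$ of $u$;
- $\frac{d\theta_{\gamma\zeta_j}}{d\theta_{\zeta_i}}(x)\ge c_*$.

The case $i=j$ is allowed.

Each arc has $O(1)$ axial children.

**Lemma 6.3.** *A given child $u'$ of $I_j'$ drives $O(L)$ children of $I_i'$.*

*Proof.* Fix $\gamma$. The set where $d\theta_{\gamma\zeta_j}/d\theta_{\zeta_i}\ge c_*$ is an arc or the whole circle, since this ratio is a Poisson kernel. Its intersection with $\gamma u'$ consists of at most two arcs, of total $\theta_{\zeta_i}$-length $O(\epsilon)$. So each $\gamma$ accounts for $O(1)$ children, and it remains to show that $O(L)$ elements $\gamma$ occur.

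The elements with $d(\zeta_i,\gamma\zeta_j)\le\rho/2$ lie in a single coset $\Gamma(\zeta_i)\gamma_0$. We may thus assume that $\Gamma(\zeta_i)$ is nontrivial, with fixed points $y_\pm$. Consider the length element
$$d\varsigma=\frac{|y_+-y_-|}{|x-y_+|\,|x-y_-|}\,d\theta ,$$
which has the same expression in every disc model. It makes each component of $\partial\mathbb D\setminus\{y_\pm\}$ a line, on which a generator of $\Gamma(\zeta_i)$ translates by at least $\kappa$.

Let $U$ be the set of points at $\theta_{\zeta_i}$-distance at least $\epsilon$ from both $y_\pm$. The density of $d\varsigma$ is at most $|x-y_+|^{-1}+|x-y_-|^{-1}$. Hence $U$ consists of at most two arcs, of total $\varsigma$-length $O(L)$, and $d\varsigma\le C\epsilon^{-1}d\theta_{\zeta_i}$ on $U$.

If $\gamma$ and $x$ are as in Definition 6.2, then $x\in U$, because $u$ is not axial. So $d\varsigma\le C(c_*\epsilon)^{-1}d\theta_{\gamma\zeta_j}$ at $x$. By invariance of $d\varsigma$, the point $\gamma_0\gamma^{-1}x$ belongs to
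$$U'=\big\{y\in\gamma_0u':\ d\varsigma\le C(c_*\epsilon)^{-1}d\theta_{\gamma_0\zeta_j}\text{ at }y\big\}.$$
This set does not depend on $\gamma$. It consists of at most three arcs, of total $\varsigma$-length $O(1)$. Only $O(L)$ of its translates under $\Gamma(\zeta_i)$ meet $U$, which completes the proof. ∎

Call a tuple of children $(u_1,\dots,u_q)$ *occupied* if $\prod u_i$ contains a solution. Call a non-axial child of $I_i'$ *exposed* if it is the $i$-th entry of an occupied tuple in which no entry $u_j$ with $j\ne i$ drives it.

**Lemma 6.4.** *Each $I_i'$ has $O(L)$ exposed children.*

*Proof.* For each exposed child $u$ of $I_i'$, choose an occupied tuple witnessing this, and a solution in that tuple. Let $\varphi_u=\sum_jc_j'\Psi_{\zeta_j,x_j}$ be the corresponding sum in (6.2).

Draw an arrow from $u$ to another exposed child $\tilde u$ of $I_i'$ if some entry of the tuple chosen for $u$ drives $\tilde u$. By Lemma 6.3, the out-degrees are at most some $E=O(L)$. By Turán's theorem, if there are more than $(2E+1)d_0$ exposed children, we can find $d_0+1$ of them with no arrow between any two.

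The corresponding $d_0+1$ vectors $\varphi_u$ lie within $\tau/r$ of $V$, and $\dim V\le d_0$. By (6.3), there are reals $\beta_u$, with $|\beta_u|\le1$ and $\beta_{u_0}=1$ for some $u_0$, such that
$$\Big\|\sum_u\beta_u\varphi_u\Big\|\le\tau_0 .$$
This sum has $h$ terms of the form $c\,\Psi_{\zeta,x}$. Apply Lemma 6.1, taking as first term the $i$-th term of $\varphi_{u_0}$.

Alternative (a) is impossible, because $u_0$ is not axial. Alternative (b) provides another term whose child drives $u_0$. If that term belongs to $\varphi_{u_0}$, this contradicts the choice of the tuple for $u_0$. Otherwise it gives an arrow to $u_0$ from another of our $d_0+1$ children, which is again a contradiction. ∎

**Lemma 6.5.** *There are at most $(CL)^q\,2^{Lq/2}$ occupied tuples.*

*Proof.* To an occupied tuple associate a map $f:\{1,\dots,q\}\to\{0,1,\dots,q\}$, as follows. Put $f(i)=0$ if $u_i$ is axial or exposed. Otherwise choose $f(i)\ne i$ such that $u_{f(i)}$ drives $u_i$.

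There are at most $(q+1)^q$ such maps. Fix one. Its cycles are disjoint and have length at least $2$, so there are at most $q/2$ of them. Mark one index on each cycle, and choose the children at the marked indices, in at most $2^{Lq/2}$ ways.

Starting from any other index, iteration of $f$ reaches a marked index or $0$. We can thus choose the remaining children one at a time, choosing $u_i$ after $u_{f(i)}$ when $f(i)\neq0$. By Lemmas 6.3 and 6.4, there are $O(L)$ possibilities each time. ∎

### 6.3. Iteration over all scales

Choose $L$ so that $(CL)^q\le2^L$ in Lemma 6.5. This fixes $\rho$ and $\tau_0$ in terms of $q,A,\kappa$.

Start with $r=1$, and apply Lemma 6.5 to every box containing a solution, for as long as (6.3) holds. Each step divides $r$ by $2^L$ and multiplies the number of boxes by at most $2^{L(q/2+1)}$. The process stops at a scale $r$ with $\tau\le r\le(d_0+1)\tau/\tau_0$, and with at most $r^{-q/2-1}$ boxes.

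Cutting these boxes down to the scale $\tau$ multiplies their number by $(r/\tau)^q$, which is bounded in terms of $q,A,\kappa$. This proves Proposition 4.3. ∎

## 7. Proof of the results on the circle problem

### 7.1. Proof of Theorem 1.3

The lower bound is due to [PR]. For the upper bound, choose $m\ge6$ with $12/m\le\epsilon$, and let $X$ satisfy the conclusion of Theorem 1.7. All estimates below are uniform in $z,w$.

Let $\nu$ be the image of the signed measure $d\mathcal N_X-dP_X$ under the increasing map $r\mapsto\ell(r)=\log(2\cosh r-2)$. For large $n$, put
$$E(n,t)=\int\chi(x-n)e^{itx}\,d\nu(x).$$

#### 7.1.1. Small frequencies

Apply the pre-trace formula to the radial function $k(r)=\chi(\ell(r)-n)e^{it\ell(r)}$. By the definition of $P_X$,
$$E(n,t)=\sum_{\lambda_j\ge1/4}\phi_j(z)\phi_j(w)\cdot2\pi\int k(r)\Phi_j(r)\sinh r\,dr .$$
For these $j$ we have $|\Phi_j(r)|\le C(1+r)e^{-r/2}$. Moving the Laplacian twice from $\Phi_j$ onto $k$ bounds the integral by $C\lambda_j^{-2}(1+|t|)^4ne^{n/2}$. The sum $\sum_{j\geq1}\lambda_j^{-2}|\phi_j(z)\phi_j(w)|$ is bounded, by the local Weyl law. Hence
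$$|E(n,t)|\le Cn\,e^{(1/2+12/m)n} \tag{7.1}$$
for $|t|\le e^{3n/m}$.

#### 7.1.2. Large frequencies

For $x\ge1$, the image of $dP_X$ has a smooth density which, together with each of its derivatives, is $O(e^x)$. Repeated integration by parts shows that it contributes $O(1)$ to $E(n,t)$ when $|t|\ge e^{3n/m}$.

The contribution of $d\mathcal N_X$ is $S_X(n,t;z,w)$. By Theorem 1.7, and complex conjugation for negative $t$, the bound (7.1) therefore holds for all integers $|t|\le e^n$.

#### 7.1.3. Removing the smoothing

View $\nu_n=\chi(\cdot-n)\,\nu$ as a measure on $\mathbb R/2\pi\mathbb Z$. It is the sum of a positive measure and a measure with density $O(e^n)$.

For any arc $I$ and any integer $T\ge1$, there are trigonometric polynomials $s_-\le\mathbf 1_I\le s_+$ of degree at most $T$, with $\int(s_+-s_-)=O(1/T)$ and with Fourier coefficients $O(1/(1+|t|))$ [Mo, Ch. 1]. Taking $T=\lfloor e^n\rfloor$, we obtain
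$$|\nu_n(I)|\le C\Big(\frac{e^n}T+\sum_{|t|\le T}\frac{|E(n,t)|}{1+|t|}\Big)\le Cn^2e^{(1/2+12/m)n}.$$
We now sum over $n\le R+2$. The values of $n$ below a fixed threshold contribute $O(1)$ in total. This gives
$$|\mathcal N_X-P_X|=O\big(R^2e^{(1/2+12/m)R}\big),$$
so $\alpha(X)\le1/2+\epsilon$. ∎

### 7.2. Proof of Theorem 1.4 and final choice of parameters

We use three known facts about $\mathbb P_g$.

1. For small $\kappa$ and large $g$, the systole is less than $\kappa$ with probability at most $C\kappa^2$, where $C$ is absolute [Mi, Theorem 4.2].
2. For fixed $\rho$, every group $\Gamma(\zeta)$ is trivial or cyclic, with probability tending to one [MT].
3. For fixed $\epsilon>0$, we have $\lambda_1\ge\frac14-\epsilon^2$ with probability tending to one [AM, Theorem 1.6].

Fix $\epsilon$, then a small $\kappa$, and then take $\rho$ from Theorem 1.3 applied with $\epsilon/2$. By the first two facts, $\alpha(X)\le\frac12+\frac\epsilon2$ with probability at least $1-C\kappa^2-o(1)$.

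On the event in the third fact, the terms of $P_X$ with $j\ge1$ are $O(e^{(1/2+\epsilon)R})$. The term $j=0$ is
$$\frac{2\pi(\cosh R-1)}{4\pi(g-1)}=\frac{e^R}{4(g-1)}+O(1).$$
The conclusion of Theorem 1.4 thus holds with probability at least $1-C\kappa^2-o(1)$. Since $\kappa$ is arbitrarily small, the theorem follows. ∎

## Appendix. List of notations

| Symbol | Meaning | Where |
|---|---|---|
| $\mathcal N_X$, $P_X$, $\alpha(X)$ | Counting function, principal term, remainder exponent | §1.1.1 |
| $\Gamma(\zeta)$, $\kappa$, $\rho$ | Group of short loops, tangle-free parameters | Def. 1.2 |
| $\ell$, $S_X$ | Modified distance, exponential sum | Not. 1.6 |
| $Q$, $\mathcal B$, $F_\mu$ | Cotangent space, tangent space, deformation | §2.1 |
| $D$, $K$, $W$ | Gradients of distances, log-chords, boundary points | Not. 2.2 |
| $\theta_\zeta$, $\psi_{\zeta,x}$, $\Psi_{\zeta,x}$, $V_\zeta$ | Visual angle, model differential, its Poincaré series, Killing part | §2.3 |
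| $\mathcal G$, $\mathcal A$, $N$ | Arcs, pieces, number of grid points | §3 |
| $\xi$, $\lambda$, $M_{I,J}$ | Random frequency, its scale, junction matrix | §4.1 |
| $H^{[k]}$ | Sum over non-backtracking walks | Lemma 4.2 |
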